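\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand\AAA{\mathbb{A}}
\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\SO{\operatorname{SO}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\ev{\operatorname{ev}}
\newcommand\si{\sigma}
\newcommand\om{\omega}
\newcommand\ga{\gamma}
\newcommand\de{\delta}

\begin{document}
\title[An upper bound for $c_1^2$]{An upper bound for $c_1^2$ of spin symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed symplectic four-manifold with integral symplectic class, which has a finite spin cover and is not ruled, satisfies $c_1^2\le 80(\chi_h+K\cdot[\om])$. For aspherical symplectic four-manifolds with good fundamental group this gives $c_1^2\le 80\chi_h$, a weak form of the Bogomolov--Miyaoka--Yau inequality. The proof compares two estimates for the power of two dividing a Donaldson invariant and then applies Furuta's theorem.
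\end{abstract}
\maketitle

\section{Introduction}

Relations among the gauge-theoretic invariants of a four-manifold can restrict its characteristic numbers. Leness computed the classes of degeneracy loci over the instanton moduli space, \cite{Leness}, with a view to finding new restrictions like those of \cite{FKLM}, which bound $c_1^2$ from below. Much less is known about bounds from above. In this note, we obtain such a bound for symplectic manifolds. The computation in \cite{Leness} is made in rational cohomology, where it does not matter that the universal bundle is only an $\SO(3)$ bundle. Our bound comes from the powers of two which rational coefficients ignore.

For a closed, connected, oriented four-manifold $X$, write $c_1^2=2\chi+3\si$ and $\chi_h=(\chi+\si)/4$, so that
\begin{equation}
\label{eq:Top}
c_1^2=\si+8\chi_h=10\chi_h+b_1-b^--1.
\end{equation}
It is conjectured that a minimal symplectic four-manifold which is not ruled satisfies the Bogomolov--Miyaoka--Yau inequality $c_1^2\le9\chi_h$; see \cite[\S4.4]{LiSurvey}, \cite{FHP}, and, for an approach through $\SO(3)$ monopoles, \cite{FL}. A weaker conjecture, arising from Gompf's work \cite{Gompf}, is that $\chi\ge0$, or equivalently $c_1^2\le12\chi_h$. The identity \eqref{eq:Top} gives an upper bound for $c_1^2$ which grows with $b_1$. We know of no general upper bound in the literature that is independent of the size of the fundamental group. We prove the following, in which $K$ denotes the canonical class.

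\begin{thm}
\label{thm:Main}
Let $(X,\om)$ be a closed, connected, symplectic four-manifold with $[\om]$ integral. Assume that $X$ has a finite spin cover and is not an $S^2$ bundle over a surface. Then
\begin{equation}
\label{eq:Main}
c_1^2(X)\le 80\left(\chi_h(X)+K\cdot[\om]\right).
\end{equation}
\end{thm}

The theorem applies to every such manifold with even intersection form, because $w_2$ then vanishes on a finite abelian cover. The term $K\cdot[\om]$ can be absorbed when the symplectic class is divisible enough.

\begin{cor}
\label{cor:Monotone}
Let $(X,\om)$ be a closed, connected, symplectic four-manifold with $K=mh$, where $h$ is an integral lift of $[\om]$ and $m>80$ is even. Then
$$
c_1^2(X)\le\frac{80m}{m-80}\,\chi_h(X).
$$
\end{cor}

A group is \emph{good}, in the sense of Serre \cite[\S I.2.6]{Serre}, if its cohomology with finite coefficients agrees with that of its profinite completion.

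\begin{cor}
\label{cor:Aspherical}
A closed, aspherical, symplectic four-manifold with good fundamental group satisfies
$$
c_1^2\le80\chi_h,\qquad\text{that is,}\qquad 18\chi+17\si\ge0.
$$
In particular, either $\chi_h\ge1$ or $\chi=\si=0$, and each value of $\chi_h$ allows only finitely many pairs $(\chi,\si)$.
\end{cor}

These results fall short of both conjectures above, and they say nothing new when $b_1$ is small. They do not follow from the known restrictions on smooth spin manifolds: the connected sum of $k$ copies of $\overline{K3}$ and $19k+1$ copies of $S^1\times S^3$ is spin and almost complex, with $\chi_h=0$ and $c_1^2=16k$.

The proof runs as follows. When $\si>0$, the group $H^1(X;\ZZ/2)$ acts freely on the instanton moduli spaces, so its order divides suitably normalized Donaldson invariants (Lemma \ref{lem:Div}). On the other hand, the leading coefficient of the Donaldson series along $[\om]$ has $2$-adic valuation exactly $1+c_1^2-\chi_h$ (Proposition \ref{prop:Lead}). Separating this coefficient from the others costs a power of two which is linear in $K\cdot[\om]$. The result is a bound on $b_1$ in which $c_1^2$ has coefficient exactly one. By \eqref{eq:Top}, this is a bound on $b^-$ in which $c_1^2$ does not appear. Furuta's theorem, applied to the cyclic covers of $X$, then bounds the signature.

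The valuation just mentioned is the one predicted by Witten's conjecture, \cite{Witten}. We assume neither that conjecture nor the simple type condition. The non-vanishing of the leading coefficient is due to Kronheimer and Mrowka and to Sivek, \cite{KMSutures,Sivek}. The corrections to the class $[\om]$ which replace simple type in \S\ref{sec:Powers} are modelled on the formulas of \cite{MooreWitten,MarinoMoore}. Ruberman and Saveliev used the action of $H^1(X;\ZZ/2)$ to study counts of flat connections in \cite{RS}. For manifolds with torsion canonical class, bounds on Betti numbers were obtained from Furuta's method in \cite{MorganSzabo,Bauer,LiQuat}. In \S\ref{sec:Compare}, we discuss what separates Theorem \ref{thm:Main} from the conjectures.

\section{Preliminaries}
\label{sec:Prelim}

\subsection{Donaldson invariants}
Let $X$ be a smooth, closed, connected, oriented four-manifold with $b^+>1$ and $\chi_h\in\ZZ$. We identify $H_2(X)$ with $H^2(X)$ and write $x\in H_0(X)$ for the class of a point. Let
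$$
\AAA(X)=\Sym\left(H_0(X;\QQ)\oplus H_2(X;\QQ)\right)\otimes\Lambda H_1(X;\QQ),
$$
where $H_i(X)$ has degree $4-i$. For $w\in H^2(X;\ZZ)$, let $D^w_X:\AAA(X)\to\QQ$ be the Donaldson invariant, normalized as in \cite{KMStructure}. Thus the moduli spaces are quotients by gauge transformations of determinant one, and $\beta\in H_i(X)$ gives the class $\mu(\beta)=-\frac14p_1(\FF)/\beta$, where $\FF$ is the universal $\SO(3)$ bundle. The invariant is supported in degrees congruent to $-2w^2-6\chi_h$ modulo $8$. Overall signs will play no role.

We say that $X$ has \emph{order at most $d$} if $D^w_X((x^2-4)^dz)=0$ for all $w$ and $z$.

\begin{thm}
\label{thm:Finite}
\cite[Thm.~5.13 and \S7]{MunozFF}, \cite[Thm.~5]{MunozBasic}
For each $g\ge1$ there is an integer $d$ such that every $X$ as above which contains a connected surface of genus $g$ and positive self-intersection has order at most $d$.
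\end{thm}

Suppose that $X$ has order at most $d$. Set $A=\QQ[x]/(x-2)^d$ and let $A^*$ be the dual vector space, regarded as an $A$-module. Let $\ev\in A^*$ be evaluation at $x=2$. Fix $\epsilon_d\in\QQ[x]$ congruent to $1$ modulo $(x-2)^d$ and to $0$ modulo $(x+2)^d$. For $z\in\AAA(X)$, define
$$
\langle z\rangle^w_X\in A^*,\qquad \langle z\rangle^w_X(a)=D^w_X(\epsilon_d\,a\,z).
$$
This bracket is $\QQ[x]$-linear, and it remains defined when the coefficients of $z$ are power series in $x-2$.

\subsection{The blow-up formula}
Let $\varsigma$ be the Weierstrass sigma function with invariants $g_2=4(x^2/3-1)$ and $g_3=(8x^3-36x)/27$. Let $\varsigma_3$ be the associated sigma function belonging to the root $e_3=-x/3$. Define
$$
B(x,t)=e^{-xt^2/6}\varsigma_3(t),\qquad S(x,t)=e^{-xt^2/6}\varsigma(t).
$$
These series lie in $\QQ[x][[t]]$. At $x=2$ they equal $e^{-t^2/2}\cosh t$ and $e^{-t^2/2}\sinh t$.

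\begin{thm}
\label{thm:Blowup}
\cite{FSBlowup}
If $\tilde X=X\#\overline{\mathbb{CP}}{}^2$ has exceptional class $E$, then for $z\in\AAA(X)$,
$$
D^w_{\tilde X}(ze^{tE})=D^w_X(zB(x,t)),\qquad
D^{w+E}_{\tilde X}(ze^{tE})=\pm D^w_X(zS(x,t)).
$$
\end{thm}

In particular, if $X$ has order at most $d$ then so does $\tilde X$.

\subsection{The Floer homology of $\Sigma\times S^1$}
Let $\Sigma\subset X$ be a connected surface of genus $g\ge1$ and let $a_i,b_i$ be a symplectic basis of $H_1(\Sigma;\ZZ)$. Set
$$
\ga_\Sigma=-2\sum_{i=1}^ga_ib_i\in\Lambda^2H_1(X;\QQ).
$$
As a bilinear form on $H^1(X)$, this is a fixed multiple of the cup product evaluated on $\Sigma$. Hence $\ga_h$ is defined for every $h\in H_2(X)$, is linear in $h$, and vanishes on spheres.

Write $\alpha=2\Sigma$, $\beta=-4x$ and $\ga=\ga_\Sigma$. Define polynomials $\zeta^\pm_k$ by $\zeta^\pm_0=1$ and
\begin{equation}
\label{eq:Recursion}
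\zeta^\pm_{k+1}=\alpha\zeta^\pm_k+k^2\left(\beta\pm(-1)^k8\right)\zeta^\pm_{k-1}+2k(k-1)\ga\zeta^\pm_{k-2}.
\end{equation}

\begin{thm}
\label{thm:Floer}
\cite{MunozRing}, \cite[\S7]{KMSutures}
\begin{enumerate}
\item
If $\Sigma^2=0$ and $w\cdot\Sigma$ is odd, then $(D^w_X\pm D^{w+\Sigma}_X)(\zeta^\pm_kz)=0$ for all $k\ge g$ and $z\in\QQ[\alpha,\beta,\ga]$.
\item
Let $g\ge2$ and let $I_g$ be the rational, $\ZZ/8$-graded instanton Floer homology of $\Sigma\times S^1$, with $w$ dual to the circle factor. The classes $\Sigma$, $x$ and $\ga$ act on $I_g$ by commuting operators, and $\ga$ is nilpotent. On the generalized $2$-eigenspace of $x$, the eigenvalues of $\Sigma$ are even integers of absolute value at most $2g-2$, and the generalized eigenspace $L_g$ for $2g-2$ is a line.
\end{enumerate}
\end{thm}

The first assertion is proved in \cite{MunozRing} with the upper sign. The lower sign follows because $D^w_X$ and $D^{w+\Sigma}_X$ are supported in degrees which differ by $4$ modulo $8$, while $\zeta^-_k$ is obtained from $\zeta^+_k$ by changing the sign of the terms of degree $2k+4$ modulo $8$.

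\subsection{Lefschetz fibrations}
By a \emph{fibration}, we mean a Lefschetz fibration over $S^2$ of genus $g\ge3$, with irreducible fibers and a chosen section. It is given by a factorization of the identity into positive, non-separating Dehn twists in the mapping class group of a pointed surface. Fiber sums are taken so as to match the sections.

\begin{thm}
\label{thm:Pencil}
\cite{DonPencils}, \cite[Thm.~3.10]{Smith}
Let $(X,\om)$ be a closed symplectic four-manifold and let $h$ be an integral lift of $[\om]$. For all large even $k$, there is a Lefschetz pencil on $X$ whose members are symplectic, irreducible, and represent $kh$.
\end{thm}

\begin{thm}
\label{thm:Auroux}
\cite{Auroux}
For each $g\ge3$ there is a fibration $f^0$ of genus $g$ with the following property. Let $f$ and $f'$ be fibrations of genus $g$ with the same number of singular fibers, the same signature, and sections of the same self-intersection. Then $f$ and $f'$ become isomorphic, as fibrations with a section, after fiber sum with sufficiently many copies of $f^0$.
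\end{thm}

\section{Powers of two in the Donaldson series}
\label{sec:Powers}

We write $\nu$ for the $2$-adic valuation on $\QQ$. Let $\AAA_\ZZ(X)\subset\AAA(X)$ be the subring generated by the classes $4\beta$, where $\beta$ is an integral homology class of dimension $0$, $1$ or $2$.

\begin{lem}
\label{lem:Div}
If $\si(X)>0$ and $z\in\AAA_\ZZ(X)$, then $4D^0_X(z)$ is an integer divisible by the order of $H^1(X;\ZZ/2)$.
\end{lem}

\begin{proof}
We have $4D^0_X(z)=\pm D^E_{\tilde X}(4Ez)$. It therefore suffices to prove that $4^rD^E_{\tilde X}(\beta_1\cdots\beta_r)$ is divisible by the order of $G=H^1(\tilde X;\ZZ/2)$ whenever the $\beta_i$ are integral.

No connection with $w_2=E$ is flat, because $w_2$ is non-zero on a sphere. An $\SO(3)$ connection with a non-trivial automorphism has holonomy in $\operatorname{O}(2)$. If it is anti-self-dual and not flat, its curvature gives a non-zero, anti-self-dual harmonic form with rational periods and with coefficients in a flat real line bundle $\eta$, which may be trivial. For each such $\eta$,
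$$
b^+(\tilde X;\eta)=b^+(X;\eta)\ge\si(X)>0,
$$
since the signature with coefficients in $\eta$ equals $\si(X)$. Hence a generic metric admits no such form; see \cite[\S4.3]{DK} and \cite[\S2]{KMStructure}. For such a metric, every connection in every moduli space $M^E_\kappa$ has trivial stabilizer in the full $\SO(3)$ gauge group. By unique continuation, so does its restriction to any connected open set. The group $G$ acts on $M^E_\kappa$ by tensor product with flat real line bundles, leaving the adjoint connection unchanged, and we conclude that this action is free.

Represent the $\beta_i$ by connected submanifolds in general position, with small tubular neighborhoods $N_i$. Let $\mathcal B_i$ be the space of $\SO(3)$ connections on $N_i$ with trivial stabilizer, modulo the full gauge group. Choose two generic sections of $\FF\otimes\CC$ over $\mathcal B_i\times\beta_i$ and let $J_i$ be the degeneracy locus on which they are dependent. This locus is dual to $c_2(\FF\otimes\CC)=-p_1(\FF)$. Therefore $4^rD^E_{\tilde X}(\beta_1\cdots\beta_r)$ is the signed count of the set
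$$
\left\{([\nabla],y_1,\dots,y_r)\in M^E_\kappa\times\textstyle\prod_i\beta_i:\ ([\nabla|_{N_i}],y_i)\in J_i\text{ for all }i\right\}.
$$
This set is finite by the usual dimension count, \cite[\S2]{KMStructure}: each bubble lowers the dimension by at least $8$ and releases conditions of total codimension at most $4$. The conditions depend only on the adjoint connection, so $G$ acts freely on the set. The configuration space is connected, so $G$ acts on the orientation of $M^E_\kappa$ through a character. Each orbit thus contributes $0$ or $\pm|G|$.
\end{proof}

If $X$ does not have simple type, or if $b_1>0$, then the Donaldson series may contain polynomial factors as well as exponentials. Removing these by repeated differentiation would introduce too many denominators. We remove them instead by a change of variables. Set
$$
\de=\frac{x-2}4,\qquad \Delta(r)=(1+\de\cosh^2r)^{-1/2}\in\QQ[e^{\pm2r}][[\de]].
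$$
Let $u,v\in\QQ[[\de]]$ be the constant terms, with respect to $e^r$, of
$$
\Delta(r)\qquad\text{and}\qquad\frac{\sinh^2r}{16(1+\de)}\,\Delta(r)
$$
respectively. At $x=2$ we have $u=1$ and $v=-1/32$. For $h\in H_2(X)$, define
\begin{equation}
\label{eq:Hat}
\hat h=uh+v\ga_h.
\end{equation}

\begin{lem}
\label{lem:Periodic}
If $\Sigma\in H_2(X;\ZZ)$ has $\Sigma^2=0$ and $w\cdot\Sigma$ odd, then $\langle e^{t\hat\Sigma}\rangle^w_X$ is a Laurent polynomial in $e^{2t}$.
\end{lem}

\begin{proof}
Represent $\Sigma$ by a connected surface of genus $g\ge1$. The invariant $D^w_X$ is the average of $D^w_X\pm D^{w+\Sigma}_X$. By Theorem \ref{thm:Floer}, it suffices to prove, for each choice of sign, that $e^{t\hat\Sigma}$ is a Laurent polynomial in $e^{2t}$ over the ring
$$
H=A[\alpha,\ga]/(\zeta^\pm_k:k\ge g).
$$
We omit the sign from the notation. By \eqref{eq:Recursion}, $\ga\zeta_k$ lies in the ideal generated by the $\zeta_j$ with $j>k$. Hence $\ga$, like $\de$, is nilpotent in $H$.

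We solve the recursion by a generating function, as Zagier did for the classical cohomology ring in \cite{Zagier}. The series $\sum_k\zeta_k\tau^k/k!$ is a polynomial in $\tau$ over $H$. Write it as $Y_1+Y_2$, where $Y_1$ collects those $\zeta_{k-1}$ for which $\pm(-1)^k=-1$. One of $Y_1,Y_2$ is even and the other is odd. Because $\beta-8=-16(1+\de)$ and $\beta+8=-16\de$, equation \eqref{eq:Recursion} says that
\begin{align*}
Y_1'+16(1+\de)\,\tau(\tau Y_1)'&=(\alpha+2\ga\tau^2)Y_2,\\
Y_2'+16\de\,\tau(\tau Y_2)'&=(\alpha+2\ga\tau^2)Y_1.
\end{align*}
Let $s_1=(1+16(1+\de)\tau^2)^{1/2}$ and $s_2=(1+16\de\tau^2)^{1/2}$. The left-hand sides are $s_1(s_1Y_1)'$ and $s_2(s_2Y_2)'$, so
\begin{equation}
\label{eq:Exp}
s_1Y_1+s_2Y_2=e^\theta,\qquad\text{where}\qquad\theta=\int_0^\tau\frac{\alpha+2\ga\tau^2}{s_1s_2}\,d\tau.
\end{equation}
Now substitute $4(1+\de)^{1/2}\tau=\sinh r$. Then $s_1=\cosh r$, while $s_2$ is a polynomial in $\tau$ because $\de$ is nilpotent. By \eqref{eq:Exp}, $e^\theta$ is a Laurent polynomial in $e^r$. Moreover,
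$$
\frac{d\theta}{dr}=\frac12\left(\Sigma+\frac{\sinh^2r}{16(1+\de)}\,\ga\right)\Delta(r).
$$
Hence $\theta=\frac12r\hat\Sigma+\varphi$, where $\varphi$ is a Laurent polynomial in $e^r$ with coefficients in the nilpotent ideal $(\de,\ga)$. It follows that $e^{r\hat\Sigma/2}=e^\theta e^{-\varphi}$ is a Laurent polynomial in $e^r$. Set $r=2t$.
\end{proof}

The same series $u$ appears in the blow-up formula.

\begin{lem}
\label{lem:Theta}
There are $T\in1+\de\,\QQ[[\de]]$ and $U_B,U_S\in1+\de\,\QQ[e^{\pm2t}][[\de]]$ such that
$$
B(x,ut)=e^{-Tt^2/2}\,U_B\cosh t,\qquad S(x,ut)=e^{-Tt^2/2}\,U_S\sinh t.
$$
\end{lem}

\begin{proof}
The function $y=S/B$ satisfies $y^{-2}=\wp-e_3$, and so $(y')^2=1-xy^2+y^4$. For real $x$ near $2$, its first pole on the positive imaginary axis is therefore at
$$
i\int_0^\infty\frac{d\eta}{(1+x\eta^2+\eta^4)^{1/2}}
=\frac i2\int_0^\pi\frac{d\phi}{(1+\de\sin^2\phi)^{1/2}}=\frac{\pi iu}2,
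$$
where we have put $\eta=\tan(\phi/2)$. Thus $\pi iu$ is a primitive period of $\wp$, and $\varsigma_3$ vanishes at half of it. At $x=2$ the cubic curve acquires a node and this period stays finite. The classical product formulas, taken with respect to this period, read
\begin{align*}
\varsigma(ut)&=u\,e^{ct^2}\sinh t\prod_{n\ge1}\frac{(1-q^ne^{2t})(1-q^ne^{-2t})}{(1-q^n)^2},\\
\varsigma_3(ut)&=e^{ct^2}\cosh t\prod_{n\ge1}\frac{(1+q^ne^{2t})(1+q^ne^{-2t})}{(1+q^n)^2},
\end{align*}
where $c$ and $q$ are holomorphic in $x$ near $2$ and $q(2)=0$. Expanding in $\de$ gives the stated decompositions over $\CC$, and the value of $B(2,t)$ shows that $T(2)=1$. Such decompositions are unique. Since $B(x,ut)$ and $S(x,ut)$ have rational Taylor coefficients, so do $T$, $U_B$ and $U_S$.
\end{proof}

For $h\in H_2(X;\ZZ)$ with $h^2>0$, define
\begin{equation}
\label{eq:Series}
\Phi_h(t)=e^{-T(h\cdot h)t^2/2}\,\langle e^{t\hat h}\rangle^0_X\in A^*[[t]].
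\end{equation}
For $k\ge1$, let $Z$ be the blow-up of $X$ at $n=k^2h^2$ points and let $F=kh-\sum_iE_i$. Then $F^2=0$ and $E_1\cdot F=1$. Theorem \ref{thm:Blowup} and Lemma \ref{lem:Theta} give
\begin{equation}
\label{eq:BlownUp}
\langle e^{t\hat F}\rangle^{E_1}_Z=\pm\,\Phi_h(kt)\,U_n\sinh t\,\cosh^{n-1}t,\qquad U_n=U_SU_B^{n-1}.
\end{equation}
Since $\de^d=0$ in $A$, the element $U_n$ is a unit of $A[e^{\pm2t}]$. For the same reason, the powers $e^{jt}$ occurring in $U_n$ satisfy $|j|\le\rho$, where $\rho$ depends on $d$ but not on $n$.

\begin{cor}
\label{cor:Laurent}
There is a finite expansion $\Phi_h(t)=\sum_ja_je^{jt}$ with $a_j\in A^*$, in which $j\equiv h^2\pmod2$ and $a_{-j}=\pm a_j$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:Periodic} and \eqref{eq:BlownUp}, $\Phi_h(kt)$ is a rational function of $e^t$ whose poles in $\CC^*$ are fourth roots of unity. This holds in particular for $k=1$. A pole of $\Phi_h(t)$ in $\CC^*$ would give five distinct poles of $\Phi_h(5t)$, so there is none. The parity of $j$ follows from \eqref{eq:BlownUp} with $k=1$. Finally, every term of $\hat h$ has degree $2$ modulo $4$, so $\Phi_h$ is either even or odd.
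\end{proof}

To find the leading term of $\Phi_h$, we turn to fibrations. Let $f:Z\to S^2$ be a fibration with fiber $F$, section $s$, and $b^+(Z)>1$. On the generalized $2$-eigenspace of $x$ in $I_g$, the operator $\hat F-F$ is nilpotent. The gluing theorem, Theorem \ref{thm:Floer} and Lemma \ref{lem:Periodic} therefore give
\begin{equation}
\label{eq:DefineC}
\langle e^{t\hat F}\rangle^s_Z=c(f)\,e^{(2g-2)t}\ev+\text{lower powers of }e^t,
\end{equation}
where $c(f)\in\QQ$ is the contribution of the line $L_g$.

\begin{lem}
\label{lem:Fibration}
If $g-1$ is a sufficiently large multiple of $6$ and $s^2=-1$, then $c(f)\neq0$ and
$$
\nu(c(f))=1+c_1^2(Z)-\chi_h(Z).
$$
\end{lem}

\begin{proof}
We first check three examples. Let $E(m)$ be a simply connected elliptic surface with $\chi_h=m$, a section $s_0$, fiber class $e$, and all fibers irreducible. For $a\ge3$ and $b$ large, the class $L=as_0+be$ is very ample and has degree at least $3$ on every curve. The members of a generic pencil in $|L|$ have at most one node. They are irreducible: otherwise there would be two components with $C_1\cdot C_2=1$ and $C_i^2=L\cdot C_i-1\ge2$, contrary to the Hodge index theorem. For
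$$
(m,a)=(2,3),\quad(4,3),\quad(4,6),
$$
the adjunction formula gives $g-1=3b-9$, $3b-15$ and $6b-66$, so $b$ can be chosen to give the required genus. Blowing up the $n=L^2$ base points gives fibrations $f_1,f_2,f_3$ with sections of square $-1$. Their values of $(\chi_h,\,c_1^2+2g-2)$ are $(2,0)$, $(4,6)$ and $(4,12)$, which are not collinear.

The surface $E(m)$ has simple type, and by \cite{KMStructure,FSSimple},
$$
D^0_{E(m)}\left((1+\tfrac x2)\exp(h)\right)=\pm\exp(h\cdot h/2)\,\sinh^{m-2}(e\cdot h).
$$
In these examples the left-hand side of \eqref{eq:DefineC} is therefore
$$
\pm\tfrac12\sinh^{m-2}(at)\,\sinh t\,\cosh^{n-1}t\;\ev.
$$
Hence $c(f_i)=\pm2^{1-m-n}$, which agrees with the lemma because $c_1^2=-n$.

Now let $f$ be any fibration of genus $g$. Removing neighborhoods of two regular fibers leaves a cobordism from $F\times S^1$ to itself, on which we take $w$ dual to the section. The induced map on $I_g$ commutes with $F$ and $x$, so it acts on $L_g$ by a scalar $\lambda(f)\in\QQ$. Up to sign, this scalar does not depend on how the two fibers are identified with a standard pointed surface, because the pointed mapping class group is perfect. The composition law gives
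$$
\lambda(f\#f')=\pm\lambda(f)\lambda(f'),\qquad c(f)=\pm c_g\lambda(f),
$$
the second equality holding when $b^+>1$. Here $c_g$ comes from the two copies of $F\times D^2$ and depends only on $g$. The first example shows that $c_g$ and $\lambda(f_1)$ are non-zero.

We claim that $\lambda(f)\ne0$ for every $f$. Let $t_1\cdots t_\ell=1$ be the factorization of $f$. Non-separating twists are all conjugate, so for each $i$ some conjugate of the factorization of $f_1$ has the form $t_iW_i=1$. The word
$$
t_1\cdots t_\ell\,W_\ell\cdots W_1
$$
describes a fiber sum $f\#f'$. A subword whose product is the identity can be carried to the end of a word by Hurwitz moves without changing any letter. Doing this to $t_\ell W_\ell$, then to $t_{\ell-1}W_{\ell-1}$, and so on, shows that $f\#f'$ is a fiber sum of $\ell$ copies of $f_1$. Thus $\lambda(f)\lambda(f')=\pm\lambda(f_1)^\ell\ne0$.

In particular $\lambda(f^0)\ne0$. By Theorem \ref{thm:Auroux}, $\nu(\lambda(f))$ depends only on the number of singular fibers, the signature, and $s^2$. All four quantities are additive under fiber sum, so $\nu(\lambda(f))$ is a linear function of the other three. When $s^2=-1$, it follows that $\nu(c(f))$ is an affine function of $c_1^2$ and $\chi_h$. The three examples determine this function.
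\end{proof}

\begin{prop}
\label{prop:Lead}
Let $(X,\om)$ be symplectic with $b^+>1$, let $h$ be an integral lift of $[\om]$, and let $M=K\cdot h$. Then the coefficients in Corollary \ref{cor:Laurent} satisfy $a_j=0$ for $|j|>M$, and $a_M=a\ev$ where
$$
\nu(a)=1+c_1^2(X)-\chi_h(X).
$$
\end{prop}

\begin{proof}
Let $k>2\rho$ be a large multiple of $12$. Blowing up the $n=k^2h^2$ base points of the pencil in Theorem \ref{thm:Pencil} gives a fibration $f:Z\to S^2$ with section $E_1$. Its genus is given by $2g-2=n+kM$, so $6$ divides $g-1$ and Lemma \ref{lem:Fibration} applies. Comparing \eqref{eq:BlownUp} and \eqref{eq:DefineC}, we find that
$$
\Phi_h(kt)\,U_n=\pm2^nc(f)\,e^{kMt}\ev+\text{lower powers of }e^t.
$$
Let $U_{n,0}\in1+\de A$ be the constant term of $U_n$. Because $k>2\rho$, the coefficient of $e^{kjt}$ on the left is $U_{n,0}a_j$. Hence $a_j=0$ for $j>M$ and $a_M=\pm2^nc(f)\ev$. The vanishing for $j<-M$ follows from Corollary \ref{cor:Laurent}. The valuation follows from $c_1^2(Z)=c_1^2(X)-n$ and $\chi_h(Z)=\chi_h(X)$.
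\end{proof}

We now compare Lemma \ref{lem:Div} with Proposition \ref{prop:Lead}.

\begin{prop}
\label{prop:Negative}
For each $d$ there is a constant $C_d$ with the following property. If $(X,\om)$ is a closed, connected, symplectic four-manifold of order at most $d$, with $[\om]$ integral, $b^+>1$ and $\si>0$, then
$$
b^-(X)\le9\chi_h(X)+10\,K\cdot[\om]+C_d.
$$
\end{prop}

\begin{proof}
Keep the notation of Proposition \ref{prop:Lead}. Let $P$ be the monic polynomial of degree $M$ with roots $-M,-M+2,\dots,M-2$. Since $M\equiv h^2\pmod 2$, applying $P(d/dt)$ to \eqref{eq:Series} at $t=0$ gives
\begin{equation}
\label{eq:Isolate}
2^MM!\,a\ev=\langle z\rangle^0_X,\qquad
z=P(d/dt)\big|_{t=0}\exp\left(t\hat h-T(h\cdot h)t^2/2\right).
\end{equation}
The Hermite polynomials have integer coefficients, so $z$ is an integer polynomial in $\hat h$ and $T$, of degree at most $M$ in $\hat h$.

The elements $y=4(x-2)$, $4h$ and $8\ga_h$ lie in $\AAA_\ZZ(X)$. Choose a positive integer $N$, depending only on $d$, such that $N\epsilon_d\in\ZZ[y]$ and such that $u-1$, $32v+1$ and $T-1$ lie in $N^{-1}y\,\ZZ[y]$ modulo $y^d$. Then, modulo $y^d$,
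$$
2^8\hat h,\ T\ \in\ \AAA_\ZZ(X)+N^{-1}y\,\AAA_\ZZ(X).
$$
In a product of any number of such elements, the terms with $d$ or more factors of $N^{-1}y$ vanish modulo $y^d$. Hence $2^{8M}N^{d-1}z$ is congruent modulo $y^d$ to an element of $\AAA_\ZZ(X)$. Evaluating \eqref{eq:Isolate} at $1\in A$ and applying Lemma \ref{lem:Div}, we see that
$$
4N^d\,2^{9M}M!\,a
$$
is an integer divisible by $2^{b_1(X)}$. Since $\nu(M!)\le M$, Proposition \ref{prop:Lead} gives
\begin{equation}
\label{eq:FirstBetti}
b_1\le c_1^2-\chi_h+10M+3+d\,\nu(N).
\end{equation}
By \eqref{eq:Top}, $b^-=10\chi_h+b_1-c_1^2-1$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
An embedded sphere of odd square would lift to the spin cover, so $X$ is minimal and is not $\mathbb{CP}^2$. As $X$ is not an $S^2$ bundle, the theorems of Taubes and Liu, \cite{Taubes,Liu}, give $c_1^2\ge0$ and $K\cdot[\om]\ge0$. If $\si\le0$, then $0\le c_1^2\le8\chi_h$ and \eqref{eq:Main} follows. So assume that $\si>0$. Every term of \eqref{eq:Main} is multiplicative under finite covers, so we may also assume that $X$ is spin. If $b_1=0$, then $0\le c_1^2\le10\chi_h$ by \eqref{eq:Top}, and again \eqref{eq:Main} follows.

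Otherwise, cut $X$ along a connected, non-separating, oriented hypersurface to obtain a cobordism $W$. Let $X_n$ be the cyclic cover of $X$ made from $n$ copies of $W$, with the pulled-back symplectic form. By Novikov additivity $\si(W)=\si(X)>0$, so $W$ contains a connected surface of positive self-intersection. This surface lifts to every $X_n$. For $n\ge2$ we have $b^+(X_n)>1$, and Theorem \ref{thm:Finite} provides a single $d$ such that all these $X_n$ have order at most $d$. By Proposition \ref{prop:Negative},
$$
b^-(X_n)\le n\left(9\chi_h(X)+10\,K\cdot[\om]\right)+C_d.
$$
Furuta's theorem, \cite{Furuta}, gives $b_2\ge\frac54|\si|$ for every closed, smooth, spin four-manifold. (The case $b_1>0$ reduces to the case $b_1=0$ by surgery on loops.) Hence $n\si(X)=\si(X_n)\le8b^-(X_n)$. Dividing by $n$ and letting $n\to\infty$, we obtain
$$
\si(X)\le72\chi_h(X)+80\,K\cdot[\om].
$$
Adding $8\chi_h(X)$ to both sides gives \eqref{eq:Main}.
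\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Monotone}]
The manifold is spin because $m$ is even. It is not ruled because $K^2$ and $K\cdot[\om]$ are both positive. Substitute $K\cdot[\om]=c_1^2/m$ in \eqref{eq:Main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Aspherical}]
After perturbing and rescaling $\om$, we may assume that $[\om]$ has an integral lift $h$. Since $X$ is aspherical and $\pi_1(X)$ is good, every class in $H^2(X;\ZZ/m)$ vanishes on some finite cover. For each $m$ there is thus a finite cover, of degree $n$ say, which is spin and on which $h$ is divisible by $m$. Applying Theorem \ref{thm:Main} to this cover, with the pullback of $\om/m$, gives
$$
n\,c_1^2(X)\le80\left(n\,\chi_h(X)+\frac nm\,K\cdot[\om]\right).
$$
Divide by $n$ and let $m\to\infty$. The remaining assertions follow because $c_1^2\ge0$.
\end{proof}

\section{Comparing the bound with the conjectures}
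\label{sec:Compare}

The constant in Corollary \ref{cor:Aspherical} arises as $80=8+8\cdot9$, where the factor $8$ comes from Furuta's theorem and the factor $9$ from Proposition \ref{prop:Negative}. The $11/8$ conjecture would lower it only to $56$. Gompf's constant $12$ is therefore beyond this method. The spin hypothesis matters because, without it, we have no lower bound for $b^-$ in terms of $\si$.

The case $b^+=1$ shows what remains. Here a minimal symplectic manifold which is not ruled has $b_1$ even and $c_1^2=9-4b_1-b^-\ge0$. Either conjecture can fail only if $b_1=2$ and $b_2=1$, so that $\chi_h=0$ and $c_1^2=1$. The canonical class of such a manifold is a positive multiple of $[\om]$. Corollary \ref{cor:Monotone} shows that it cannot become divisible by $82$ in any finite cover. In particular, such a manifold cannot be aspherical with good fundamental group. We are not able to exclude, for example, a symplectic manifold homotopy equivalent to $\mathbb{CP}^2\#2(S^1\times S^3)$.

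The term $K\cdot[\om]$ is the cost, in \eqref{eq:Isolate}, of separating the canonical class from the other exponents of the Donaldson series. Some term of this kind is needed in any bound like \eqref{eq:FirstBetti} that is to hold for all signatures, as the products $\Sigma\times T^2$ and the surfaces $E(m)$ show. We have made no attempt to optimize its coefficient. These examples suggest the following sharp form, in which equality holds for $\Sigma\times T^2$ when the torus has area one.

\begin{conj}
If $(X,\om)$ is a closed, minimal, symplectic four-manifold with $b^+>1$ and $[\om]$ integral, then
$$
b^-(X)\le9\chi_h(X)+K\cdot[\om]+3.
$$
\end{conj}

\end{document}
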